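\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Agg}{Agg}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\title{Fourier Phase Retrieval:\\ Recovery from a Bounded Number of Photons per Pixel}
\author{Claude}
\date{Autonomous unpublished manuscript}

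\begin{document}
\maketitle

\begin{abstract}
We study the phase problem of coherent imaging: an image with $n^d$ complex pixels, $d\ge2$, is to be recovered from a single oversampled diffraction pattern, with no mask and no reference wave. We show that for images with independent Gaussian pixels, the number of photons needed per pixel does not grow with the size of the image. From Poisson data with $\lambda$ photons per pixel one can recover the image, up to a global phase and the twin image, with relative mean squared error at most $C\min\{\lambda,n\}^{-c}$. For fixed $\lambda$ the expected running time is $n^{d+o(1)}$. Conversely, no estimator has error below $e^{-\lambda/2}-o(1)$. Thus a total of order $n^d$ photons is necessary and sufficient for any fixed accuracy, as it is when the phases are measured. The proof recovers the Fourier transform on windows of bounded size and then aligns the windows. In two dimensions, aligning neighbouring windows is not enough, and we use long-range correlations created by the edge of the support.
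\end{abstract}

\section{Introduction}

In phase retrieval one has to recover a vector $x$ from noisy values of
\begin{equation}\label{eq:meas}
|\inr{a_i,x}|^2,\qquad i=1,\ldots,N.
\end{equation}
Eldar and Mendelson \cite{EM} showed that, for independent subgaussian vectors $a_i$ satisfying a nondegeneracy condition, this takes essentially as many measurements as the linear problem. In the applications that motivate the question, however, the $a_i$ cannot be drawn at random. The vector $x$ is an image, and \eqref{eq:meas} is the squared modulus of its Fourier transform, observed by counting photons. Photons damage the specimen, so the basic question is how many of them are needed.

For noiseless Fourier data, uniqueness is classical. In dimension $d\ge2$ a generic image is determined by its oversampled pattern, up to trivial ambiguities, because its $z$-transform is irreducible \cite{BS,Hayes}. This led to methods that factor a polynomial or follow its zero set \cite{IL,LFB}, although iterative methods \cite{Fienup} are the ones used in practice. Irreducibility says nothing about noise, and Barnett, Epstein, Greengard and Magland \cite{BEGM} showed that the problem is often badly conditioned. Guarantees that are uniform over broad classes of images have instead been obtained by changing the experiment, most often by inserting random masks \cite{Fan,CLS,HL}.

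Elser and Eisebitt \cite{EE} proposed that reconstruction from noisy data becomes possible once the number of photons \emph{per pixel} exceeds a threshold. They studied a model with periodic contrast by means of mutual information, and suggested images with a known support as the next case. To our knowledge, it has not been proved that a bounded number of photons per pixel is enough for such images.

Here we prove this for complex Gaussian images supported on a cube, in every dimension $d\ge2$, with an algorithm that runs in almost linear time. The result cannot be deduced from a stability inequality of the kind proved in \cite{EM}. Indeed, shift a Gaussian image by one pixel and delete the row that leaves the support. The new image is almost orthogonal to the old one and to its twin, but the Fourier magnitudes change by a relative amount of only $O(n^{-1/2})$. Recovery at a fixed noise level must therefore use the independence of the noise.

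The proof has two parts. The first shows that the intensities on a window of the detector determine the Fourier transform on a smaller window, up to a phase and a conjugation. It is a local and quantitative form of irreducibility. We use the zero-set viewpoint of \cite{LFB} and a residue argument related to the trace test of numerical algebraic geometry \cite{SVW}.

The second part aligns the windows. Comparing neighbours leads to group synchronization on a grid. For phases on a planar grid with independent smooth noise, this is impossible at every positive noise level \cite{AMMSS}, which is an analogue of the Mermin--Wagner theorem. In statistical mechanics, long-range interactions remove this obstruction \cite{KP}. In our problem the sharp edge of the support provides such an interaction: Fourier values on a common row have correlation of order $1/\text{distance}$. Most of the work goes into showing that this weak signal survives the errors made on all smaller scales.

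Section~\ref{sec:main} states the results. Section~\ref{sec:stab} contains the local stability theorem, and Section~\ref{sec:noise} the algorithm and its analysis. Section~\ref{sec:linear} proves the lower bound and compares with linear measurements.

We write $c,C$ for positive absolute constants, whose values may change, and $a\lesssim b$ for $a\le Cb$. For matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm. An average over a finite set is denoted by $\avg$.

\section{Problem Formulation and Main Results}\label{sec:main}

\subsection{Assumptions on the Image and the Measurements}

Let $n$ be odd and $I_n=\{-\frac{n-1}2,\ldots,\frac{n-1}2\}$. The image $x=(x_j)_{j\in I_n^d}$ has independent standard complex Gaussian entries. Its Fourier transform is
$$
f(z)=n^{-d/2}\sum_{j\in I_n^d}x_je^{2\pi i\,j\cdot z/n},\qquad z\in\C^d.
$$
The detector is the threefold oversampled grid $\Gamma=(\frac13\Z)^d$, taken modulo $n$. Given $x$, the data are independent counts
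\begin{equation}\label{eq:model}
y_p\sim{\rm Poisson}\big(3^{-d}\lambda|f(p)|^2\big),\qquad p\in\Gamma/n\Z^d.
\end{equation}
The expected number of photons is $\lambda n^d$, that is, $\lambda$ per pixel.

The data cannot distinguish $x$ from $e^{i\theta}x$ or from the twin image $e^{i\theta}(\bar x_{-j})_j$. If $\C$ is identified with $\R^2$, these ambiguities are the action of $O(2)$ on the values of $f$. For an estimate $\hat x$ with transform $\hat f$, put
$$
\err(\hat x,x)=\min_{\gamma\in O(2)}n^{-d}\sum_{p\in\Z^d/n\Z^d}|\gamma\hat f(p)-f(p)|^2.
$$
By Parseval's identity, this is the squared distance per pixel from $\hat x$ to the nearest image equivalent to $x$. The estimate $\hat x=0$ has expected error $1$.

\subsection{Noisy Recovery Results}

\begin{Theorem}\label{thm:main}
For every $d\ge2$ there are constants $c_d,C_d>0$ for which the following holds. For every odd $n$ and every $\lambda>0$, there is a randomized estimator $\hat x$, based on the data \eqref{eq:model}, such that
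$$
\E\,\err(\hat x,x)\le C_d\min\{\lambda,n\}^{-c_d}.
$$
For fixed $d$ and $\lambda$, its expected running time is $n^{d+o(1)}$.
\end{Theorem}

Running time is counted in operations on real numbers, including draws from standard distributions. The converse is much simpler.

\begin{Proposition}\label{prop:lower}
For fixed $d$ and $\lambda$, every sequence of estimators satisfies $\liminf_{n}\E\,\err(\hat x,x)\ge e^{-\lambda/2}$.
\end{Proposition}

Hence, for every $\eps\in(0,1)$ and all large $n$, the least number of photons that gives error $\eps$ lies between two positive multiples of $n^d$. The multiples depend only on $\eps$ and $d$.

\subsection{Technical Tools}

We use the following Gaussian form of the Brascamp--Lieb inequality.

\begin{Theorem}[\cite{CDP}]\label{thm:BL}
Let $G$ be a standard Gaussian vector. Let $\Pi_1,\ldots,\Pi_m$ be orthogonal projections with $\sum_i\Pi_i\preceq KI$, where $K\ge1$. If $\phi_i\ge0$ is a function of $\Pi_iG$, then $\E\prod_i\phi_i\le\prod_i(\E\phi_i^K)^{1/K}$.
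\end{Theorem}

\begin{Corollary}\label{cor:BL}
In this setting, let $Z_i$ be a square integrable function of $\Pi_iG$ with values in a Euclidean space. Then
\begin{equation}\label{eq:var}
\Var\Big(\sum_iZ_i\Big)\le K\sum_i\Var Z_i .
\end{equation}
If $m\ge K$, each $Z_i$ is symmetric and $|Z_i|\le2$, then $\E|m^{-1/2}\sum_iZ_i|^4\lesssim K^2$.
\end{Corollary}

\begin{proof}
For bounded, centred, scalar $Z_i$, take $\phi_i=e^{tZ_i}$ and let $t\to0$. The general case of \eqref{eq:var} follows by approximation and by summing over coordinates. For the second claim, fix a vector $g$. By Theorem~\ref{thm:BL}, the bound $\cosh u\le e^{u^2/2}$ and $m\ge K$,
$$
\E e^{t\inr{g,\sum Z_i}}\le\prod_i\big(\E e^{K^2t^2\inr{g,Z_i}^2/2}\big)^{1/K}\le\prod_i\big(\E e^{mKt^2\inr{g,Z_i}^2/2}\big)^{1/m}.
$$
Average over a standard Gaussian $g$, using H\"older's inequality, with $t^2=1/(8mK)$. This gives $\E\exp(|\sum Z_i|^2/(16mK))\le\sqrt2$.
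\end{proof}

The second tool is Gebelein's inequality for even functions.

\begin{Lemma}\label{lem:even}
Let $G,G'$ be jointly Gaussian and centred. Assume that every linear functional of $G$ has correlation at most $\rho$ with every linear functional of $G'$. If $\Phi(G),\Phi'(G')$ are even, square integrable, vector-valued functions, then
$$
|\E\inr{\Phi,\Phi'}-\inr{\E\Phi,\E\Phi'}|\le\rho^2\|\Phi\|_{L_2}\|\Phi'\|_{L_2}.
$$
\end{Lemma}

\begin{proof}
We may assume that $\rho\le1$. Pass to canonical coordinates and expand in Hermite polynomials. The terms of degree $k$ are multiplied by at most $\rho^k$, and there are no terms of degree one.
\end{proof}

\section{Stability Results}\label{sec:stab}

Until Section~\ref{sec:high} we take $d=2$. The covariance of $f$ is
$$
\E f(z,w)\overline{f(z',w')}=D(z-\bar z')D(w-\bar w'),\qquad D(z)=\frac{\sin\pi z}{n\sin(\pi z/n)}.
$$
In particular, the functions $f(\cdot,s)$ are independent for distinct integers $s$ modulo $n$. The values $f(t+\nu,s)$, for a fixed real $\nu$ and distinct integer points $(t,s)$ modulo $n$, are independent standard complex Gaussians.

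Let $Q=J\times J'$ be a half-open square with integer corners and side $\ell$, and let $g:\Gamma\cap Q\to\C=\R^2$. For $\nu\in\{0,\frac13\}$, define the $2\times\ell$ real matrix
$$
\cE_Q^\nu g=\Big(\ell^{-1/2}\sum_{t\in J\cap\Z}(-1)^tg(t+\nu,s)\Big)_{s\in J'\cap\Z}.
$$
Exchanging the two coordinates gives two more matrices. We call these four the \emph{edge matrices}, since they pick out the frequencies at the edge of the support. We write $\cE_Qg$ for any one of them. For a $2\times\ell$ matrix, put $|a|^2=\ell^{-1}\|a\|^2$. Finally, set
$$
\|g\|_Q^2=\ell^{-2}\sum_{p\in Q\cap\Z^2}|g(p)|^2+\sum|\cE_Qg|^2,
$$
where the last sum is over the four edge matrices. Throughout, $\alpha=10^{-4}$.

\begin{Theorem}\label{thm:local}
There is an absolute constant $A$ for which the following holds. Let $\ell$ be large, $r=\ell^{1+\alpha}$, $n\ge r^2$ and $Q=[0,\ell)^2$. Let $h$ have the same law as $f$, with arbitrary dependence between them. Assume that, with probability at least $1-1/r$,
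$$
\big||h(p)|^2-|f(p)|^2\big|\le r^{-A}\quad\text{for all }p\in\Gamma\text{ with }\|p\|_\infty\le9r.
$$
Then $\E\min_{\gamma\in O(2)}\|\gamma h-f\|_Q^2\lesssim\ell^{-1/5}$.
\end{Theorem}

\subsection{Properties of a Typical Pair}

Put $f^*(z,w)=\overline{f(\bar z,\bar w)}$, $\Psi=hh^*-ff^*$ and $R=4\ell$. Also put
$$
\omega(z,w)=\cosh(\pi\im z)\cosh(\pi\im w),\qquad \D_u=\{|z|\le u,\ |w|\le u\}.
$$
Let $\cZ=\{f=0\}\subset\C^2$. By Sard's theorem, applied to the constant term of $f$, this is almost surely a smooth curve.

Let $\tau=r^{-A_1}$, where the large constant $A_1$ will be fixed later, and $A$ after it. Exponents denoted by $C$ do not depend on $A_1$ or $A$. A \emph{row} is a line $w=s$ with $s\in\{0,\ldots,\ell-1\}$. Every statement about rows is also made, and proved in the same way, for columns.

\begin{Lemma}\label{lem:typ}
If $A$ is large enough in terms of $A_1$, then with probability at least $1-C/r$ the following hold for every row $w=s$.
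\begin{enumerate}
\item[(i)] $|f|,|h|,|\nabla f|,|\nabla h|\lesssim r\omega$ on $\D_{8r}$.
\item[(ii)] $|\Psi|,|\nabla\Psi|\le\tau^2\omega^2$ on $\D_{3r}$.
\item[(iii)] The row has at most $r^C$ zeros of $f$ with $|z|\le2r$, and $|f^*f_z|\ge r^{-C}\omega^2$ at each of them.
\item[(iv)] $|f|\ge r^{-C}\omega$ on $\Gamma\cap Q$ and on the circle $|z|=R$, $w=s$.
\item[(v)] $\displaystyle\int_{\cZ\cap\D_{2r}}\Big(\frac{\omega^2}{|f^*||\nabla f|}\Big)^{5/4}\frac{\omega}{|\nabla f||w-s|}\,d{\rm Area}\le r^C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\eta=(\im z,\im w)$ and $V=\E|f(z,w)|^2=D(2i\eta_1)D(2i\eta_2)$. For $|u|\le10r$, $D(2iu)$ is comparable to $e^{2\pi|u|}/(1+|u|)$. Hence $r^{-2}\omega^2\lesssim V\lesssim\omega^2$ on $\D_{10r}$.

(i) By the sub-mean value property, $\sup_{\D_{9r}}|f/\omega|^8\lesssim\int_{\D_{10r}}|f/\omega|^8$, and this has expectation $O(r^4)$. Apply Markov's inequality and Cauchy's estimates, and do the same for $h$.

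(ii) The function $\Psi$ has frequencies in $[-2\pi,2\pi]^2$ and equals $|h|^2-|f|^2$ on $\R^2$. By Poisson summation, $\Psi(u)=\sum_{p\in\Gamma}\Psi(p)\phi(u-p)$ on $\R^2$, for a fixed Schwartz function $\phi$. On $[-8r,8r]^2$, the supremum of the part with $\|p\|_\infty>9r$ has expectation $O(r^{-A-1})$. So $|\Psi|\lesssim r^{-A}$ on that square, with the required probability.

For real $w$, the function $\Psi(z,w)e^{\pm2\pi iz}$ is $O(r^2)$ on the upper (lower) half-disc of radius $8r$, and $O(r^{-A})$ on its diameter. The two-constants theorem bounds it by $Cr^{2-cA}$ on the half-disc of radius $4r$. Repeat this in the variable $w$ and use Cauchy's estimates.

(iv) At any one point, $\Pr(|f|\le\kappa\omega)\lesssim\kappa^2r^2$. On the event in (i), $|f|/\omega$ is $Cr$-Lipschitz. Take a union bound over $\Gamma\cap Q$ and over a $c\kappa/r$-net of the circles, with $\kappa=r^{-6}$.

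(iii) and (v). Condition on $f(z,w)=0$. The covariance of $f(z,w)$ and $f(\bar z,\bar w)$ is $1$, and $V\ge1+c|\eta|^2$. So $f^*$ is a centred complex Gaussian with variance $V-1/V\gtrsim V\min\{1,|\eta|^2\}$.

The conditional variance of $f_z$ is $V$ times the variance of $2\pi j/n$, where $j\in I_n$ has probability proportional to $e^{-4\pi j\eta_1/n}$. The atoms of this law are $O(r/n)$, so the conditional variance of $f_z$ lies between $cV/r^2$ and $CV$.

The Kac--Rice formula \cite{AW} gives
$$
\E\int_{\cZ}\Phi\,d{\rm Area}=\int_{\C^2}\frac{\E[\Phi|\nabla f|^2\mid f=0]}{\pi V},
$$
and the same formula holds for a sum over the zeros on a row, with $f_z$ in place of $\nabla f$. For (v), bound $\E[|f^*|^{-5/4}|f_z|^{-1/4}\mid f=0]$ by H\"older's inequality with exponents $4/3$ and $4$. A complex Gaussian has negative moments of every order below $2$. So the integral in (v) has expectation at most
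$$
r^C\int_{\D_{2r}}\frac{\min\{1,|\eta|\}^{-5/4}}{|w-s|}\le r^{C'}.
$$
Here we integrated first over ${\rm Re}\,w$, which gives a logarithm of $|\eta_2|$, and then over $\eta\in\R^2$.

In the same way, the sum of $(\omega^2/|f^*f_z|)^{1/4}$ over the zeros in (iii) has expectation at most $r^C$. By (i), each term is at least $cr^{-1/2}$. Markov's inequality and a union bound over the rows complete the proof.
\end{proof}

\subsection{The Zeros on a Row}

Assume that (i)--(v) hold and that $A_1$ is large. At a zero in (iii), we have $|hh^*|\le\tau^2\omega^2$ and $|(hh^*)_z|\ge r^{-C}\omega^2$. By (i), one of $|h|,|h^*|$ is at least $r^{-C}\omega>2\tau\omega$. The other is then at most $r^C\tau^2\omega<\tau\omega$. We call the zero \emph{direct} if $|h|$ is the small one, and \emph{reflected} otherwise.

\begin{Lemma}\label{lem:trace}
If $A_1$ and $\ell$ are large enough, then on each row all zeros with $|z|<R$ are of the same kind.
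\end{Lemma}

\begin{proof}
By (iv), the mean of $\log|f(\cdot,s)|$ on $|z|=R$ is at least $2R-C\log r$. By (i) and (iv), $|f(0,s)|\lesssim r$ and no zero is within $r^{-C}$ of the origin. Jensen's formula shows that there are at least $cR/\log r$ zeros in the disc.

Let $m\ge2$ be a constant, to be chosen. If both kinds occur, we can pick a zero $\zeta_1$ of one kind and distinct zeros $\zeta_2,\ldots,\zeta_m$ of the other. Let $\psi$ be a smooth function that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Let $\chi$ be either $\psi(|h|/\tau\omega)$ or $1-\psi(|h|/\tau\omega)$, whichever equals $1$ at $(\zeta_1,s)$. Then $\chi(\zeta_i,s)=0$ for $i\ge2$. Let $\beta$ be a smooth cutoff that equals $1$ on $\D_r$, is supported in $\D_{2r}$ and has bounded gradient. Put
$$
G(z,w)=\frac{f(z,s)}{\prod_{i\le m}(z-\zeta_i)}\left(\frac{\sin(\pi(w-s)/m)}{\pi(w-s)/m}\right)^m .
$$
This function is entire. By (i) and the maximum principle near the $\zeta_i$,
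$$
|G|\le C_mr\omega\ \text{ on }\D_{2r},\qquad|G|\le C_mr^{1-m}\omega\ \text{ on }\D_{2r}\setminus\D_r .
$$

The form $\Omega=dw/f_z=-dz/f_w$ is holomorphic on $\cZ$ and has length $1/|\nabla f|$. Consider the compactly supported form $\beta\chi G\Omega/(w-s)$ on $\cZ$. Its possible poles are simple and lie on the row. The factor $G$ cancels all of them except those at the $\zeta_i$, and $\chi$ kills the residues at $\zeta_2,\ldots,\zeta_m$. The remaining residue is $1/\prod_{i\ge2}(\zeta_1-\zeta_i)$. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
(2R)^{-m}\lesssim\int_{\cZ}\frac{|\nabla(\beta\chi)|\,|G|}{|\nabla f||w-s|}\,d{\rm Area}.
\end{equation}

By (i), $|f^*||\nabla f|\lesssim r^2\omega^2$. So (v) bounds the contribution of $\nabla\beta$ by $C_mr^{C-m}$.

Next, $|\nabla\chi|\lesssim r/\tau$, and $\nabla\chi$ vanishes unless $\tau\omega\le|h|\le2\tau\omega$. At such a point of $\cZ$, (ii) gives $|h^*|\le\tau\omega$. Hence
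$$
|f^*||\nabla f|=|\nabla(ff^*)|\le|\nabla(hh^*)|+\tau^2\omega^2\lesssim r\tau\omega^2 .
$$
So (v) bounds the contribution of $\nabla\chi$ by $C_mr^C\tau^{-1}\tau^{5/4}$.

Thus \eqref{eq:stokes} gives $(8\ell)^{-m}\le C_mr^C(r^{-m}+\tau^{1/4})$, where $C$ does not depend on $m$. Since $r/\ell=\ell^\alpha$, this is false for large $\ell$ if we first take $m$ large and then $A_1$ large.
\end{proof}

We fix $A_1$ and $A$ accordingly, and call a row direct or reflected according to its zeros. For $0\le t\le\ell$, define
$$
X_s^f(t)=\frac1{2\pi}\int_{-\pi}^{\pi}\im\Big(\frac{Re^{i\theta}+t}{Re^{i\theta}-t}\Big)\log|f(Re^{i\theta},s)|\,d\theta .
$$

\begin{Lemma}\label{lem:row}
On a direct row there is a real $\theta_s$ such that, at every $(t,s)\in\Gamma\cap Q$,
$$
h/f=(1+O(\tau))\exp i\big(\theta_s+X_s^h(t)-X_s^f(t)\big).
$$
On a reflected row the same holds with $h^*$ in place of $h$.
\end{Lemma}

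\begin{proof}
Let $u=f(\cdot,s)$ and $v=h(\cdot,s)$. Let $q$ be $v/u$ with its principal parts in $|z|<R$ removed. There are at most $r^C$ poles, all simple, with residues at most $r^C\tau^2$. By (i), the points in (iv) are at distance at least $r^{-C}$ from the poles. So $q=v/u+O(r^C\tau^2)$ at those points.

On the circle $|z|=R$, (i), (ii) and (iv) give $(v/u)(v/u)^*=1+O(r^C\tau^2)$ and $r^{-C}\le|v/u|\le r^C$. Hence $qq^*=1+O(\tau)$ on the circle, and therefore on the disc. So $q$ has no zeros in the disc, and $|q|=1+O(\tau)$ on its real diameter. On the circle, $\log|q|=\log|v|-\log|u|+O(\tau)$. Schwarz's integral formula for $\log q$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

The kernel defining $X_s^f$ is odd in $\theta$, while $V(Re^{i\theta},s)$ is even. So we may replace $f$ in the integral by $f/\sqrt V$, which is a standard complex Gaussian at each point. It follows that $X_s^f(t)$ is centred, that $X_s^f(0)=0$, and that each moment of $\ell\sup_t|\partial_tX_s^f|$ is bounded by a constant. The functions $X_s^f$ are independent for different $s$.

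Let $\Theta=\ell^{1/100}$. By Markov's inequality with high moments, with probability at least $1-C/\ell$ the following hold for both $f$ and $h$, on rows and on columns.
\begin{enumerate}
\item[(a)] $|\partial_tX_s|\le\Theta/\ell$.
\item[(b)] For integer $t$, the average of $X_s(t)$ over any $\lceil\sqrt\ell\,\rceil$ consecutive rows is at most $\Theta\ell^{-1/4}$ in absolute value.
\item[(c)] $|\sum_{t\in J}(-1)^tf(t+\nu,s)|\le\Theta|J|^{1/2}$ for every interval of integers $J\subset[0,\ell)$ and $\nu\in\{0,\frac13\}$.
\end{enumerate}

\emph{All rows and columns are of the same kind.} Consider a unit edge of $\Z^2\cap Q$. By Lemma~\ref{lem:row} and (a), the increment of $\arg h$ along it is $\pm$ the increment of $\arg f$, up to $O(\Theta/\ell)$ modulo $2\pi$. The sign is given by the kind of the line containing the edge. Sum around a unit cell. We find that twice the sum of the increments of $\arg f$ over the reflected sides is $O(\Theta/\ell)$ modulo $2\pi$.

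Call a cell exceptional if this relation holds for some nonempty proper subset of its sides. The phases of $f$ at the corners are independent and uniform. So a cell is exceptional with probability $O(\Theta/\ell)$, and cells with disjoint corners are independent. Testing three such cells shows that, with probability $1-O(\ell(\Theta/\ell)^3)$, every row and every column of cells contains a cell that is not exceptional. The four sides of such a cell are of the same kind, which proves the claim. Replacing $h$ by $h^*$ if necessary, which preserves (a) and (b), we may assume that all lines are direct.

\emph{The phase of $h/f$ is almost constant.} Let $Y_s=X_s^h-X_s^f$, and let $|s-s'|\le\sqrt\ell$. Apply Lemma~\ref{lem:row} to the rows $s,s'$ and the columns $0,t$. With (a), it gives $Y_s(t)-Y_{s'}(t)=O(\Theta\ell^{-1/2})$ modulo $2\pi$ for every integer $t$. The left side vanishes at $t=0$ and has increments $O(\Theta/\ell)$. So the bound holds without reduction modulo $2\pi$. Averaging over $s'$ and using (b) gives $Y_s(t)=O(\Theta\ell^{-1/4})$. The same holds on columns.

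Thus there is $\gamma\in O(2)$ such that, at the grid points of each row and column,
$$
\gamma h=(1+\varphi)f+O(\tau r),\qquad|\varphi|\lesssim\Theta\ell^{-1/4},
$$
where $\varphi$ is $C\Theta/\ell$-Lipschitz along that line.

\emph{The edge matrices.} Cut a row into $O(\ell^{1/4})$ intervals of length at most $\ell^{3/4}$. On each of them, $\varphi$ has supremum and variation $O(\Theta\ell^{-1/4})$. Summation by parts and (c) give
$$
\Big|\ell^{-1/2}\sum_t(-1)^t(\varphi f)(t+\nu,s)\Big|\lesssim\ell^{-1/2}\cdot\ell^{1/4}\cdot\Theta\ell^{-1/4}\cdot\Theta\ell^{3/8}\le\ell^{-1/10}.
$$
Since (c) also gives $|f|\le\Theta$ at these points, $\|\gamma h-f\|_Q\lesssim\ell^{-1/10}$ outside an event of probability $O(1/\ell)$. The fourth moments of $\|f\|_Q$ and $\|h\|_Q$ are bounded, so that event contributes $O(\ell^{-1/2})$ to the expectation. \qed

\section{Noisy Measurements}\label{sec:noise}

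\subsection{Preliminaries: Reduction to a Gaussian Field}

Let $0<\sigma<1/2$ and $\lambda\ge9\sigma^{-2}$. By discarding photons at random, we may assume that $y_p$ has mean $|f(p)|^2/\sigma^2$. Draw $y_p'$ from the Gamma distribution with shape $y_p+1$. A noncentral chi-square law is a Poisson mixture of Gamma laws, so $\sigma\sqrt{y'_p}$ has the law of $|f(p)+\sigma\xi_p|$, where $\xi_p$ is a standard complex Gaussian. We may therefore assume that we observe $|F|$, where
$$
F=f+\sigma\xi\quad\text{on }\Gamma/n\Z^2
$$
and the $\xi_p$ are independent. The law of $F$ is invariant under $O(2)$ and under translations.

The next lemma limits the dependence between parallel strips. It is important that $K$ does not depend on $n$ or $\ell$, and is only logarithmic in $1/\sigma$.

\begin{Lemma}\label{lem:strips}
Let $\ell,\theta\ge1$ and $K=C\theta^2\log^4(1/\sigma)$. Let $t_1,\ldots,t_m\in\R/n\Z$ have pairwise distances $\Delta_{ij}\ge\ell$. Let $E_i\subset L_2$ be the span of the real and imaginary parts of the values $F(t,s)$ with ${\rm dist}(t,t_i)\le\theta\ell$. Then:
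\begin{enumerate}
\item[(a)] the orthogonal projections onto the $E_i$ sum to at most $KI$;
\item[(b)] an element of $E_i$ and an element of $E_j$ have correlation at most $K\ell/\Delta_{ij}$.
\end{enumerate}
The same holds with the coordinates exchanged.
\end{Lemma}

\begin{proof}
Both claims are trivial if $n\le K\ell$, so assume that $n>K\ell$. Claim (a) is equivalent to $\|\sum v_i\|_{L_2}^2\le K\sum\|v_i\|_{L_2}^2$ for $v_i\in E_i$. The real and imaginary parts of $F$ are independent and have the same law. Take the discrete Fourier transform in $s$. The variance of a linear functional then splits as a direct sum of forms in one variable. Up to a common factor, each of them is either $\sigma^2\|v\|_2^2$, for which both claims are clear, or
$$
\mathcal Q(v)=\frac3n\sum_{j\in I_n}|\hat v(u_j)|^2+\sigma^2\|v\|_2^2,\qquad\hat v(u)=\sum_tv(t)e^{itu},\quad u_j=\frac{2\pi j}n .
$$
It suffices to treat $\mathcal Q$.

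Let $v_i$ be supported on the points of $\frac13\Z$ within $\theta\ell$ of $t_i$, and put $p_i(u)=e^{-it_iu}\hat v_i(u)$. Below, norms of $p_i$ are taken in $L_2[-\pi,\pi]$. By Parseval's identity, $\|p_i^{(k)}\|\lesssim(\theta\ell)^k\|v_i\|_2$. Cut $[-\pi,\pi]$ into intervals of length about $1/(\theta\ell)$, and no larger. On each of them, approximate $p_i$ by its Taylor polynomial of degree $k-1$. Markov's inequality for polynomials, in its $L_2$ form, gives
$$
\|p_i'\|\lesssim\theta\ell k^2\Big(\|p_i\|+\frac{\|v_i\|_2}{(k-2)!}\Big).
$$
Take $k$ of order $\log(1/\sigma)$, so that $1/(k-2)!\le\sigma$. Also, $\|p_i\|^2\lesssim n^{-1}\sum_j|p_i(u_j)|^2+n^{-2}\|p_i'\|^2$. Since $n>K\ell$, the last term can be absorbed, and
\begin{equation}\label{eq:sobolev}
\|p_i\|^2+\ell^{-2}\|p_i'\|^2\lesssim\theta^2\log^4(1/\sigma)\,\mathcal Q(v_i).
\end{equation}

For (a), cut $[-\pi,\pi]$ into intervals $J$ of length about $1/\ell$. For $u\in J$,
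$$
\Big|\sum_ip_i(u)e^{it_iu}\Big|^2\lesssim\int_J\Big(\ell\Big|\sum_ip_i(u')e^{it_iu}\Big|^2+\ell^{-1}\Big|\sum_ip'_i(u')e^{it_iu}\Big|^2\Big)du'.
$$
The large sieve inequality \cite{MV} gives $n^{-1}\sum_{u_j\in J}|\sum_ic_ie^{it_iu_j}|^2\lesssim\ell^{-1}\sum_i|c_i|^2$ for all $c_i\in\C$. Sum over $J$ and use \eqref{eq:sobolev}.

For (b), we may assume that the two supports are disjoint, since otherwise $K\ell/\Delta_{ij}\ge1$. The covariance is then $\frac3n\sum_k(p_i\bar p_j)(u_k)e^{i(t_i-t_j)u_k}$. The partial sums of $n^{-1}e^{i(t_i-t_j)u_k}$ are $O(1/\Delta_{ij})$. The supremum and the variation of $p_i\bar p_j$ are at most a constant times $\|p_i\|\|p_j\|+\|p_i'\|\|p_j\|+\|p_i\|\|p_j'\|$. Sum by parts and use \eqref{eq:sobolev}.
\end{proof}

\subsection{The Recovery Algorithm}

\paragraph{Parameters.} We may assume that $\min\{\lambda,n\}$ is large. Let $L=\lfloor\min\{\lambda,n\}^{c}\rfloor$ for a small absolute $c$, and let $B=\lfloor L^{1/50}\rfloor$. Let $k_*$ be maximal with $L\prod_{k<k_*}2^kB\le n$. Double as many of the factors $2^kB$ as this inequality allows, and call the resulting numbers $B_k$. Thus $B_k\in\{2^kB,2^{k+1}B\}$, where we put $B_{k_*}=2^{k_*}B$. Set
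$$
\ell_0=\Big\lfloor n\Big/\prod_{k<k_*}B_k\Big\rfloor\in[L,BL],\qquad\ell_{k+1}=B_k\ell_k,\qquad r=\ell_0^{1+\alpha},\qquad\sigma=r^{-A-3}.
$$
If $c$ is small enough, then $n\ge r^2$ and $\lambda\ge9\sigma^{-2}$. Let $K$ be the constant of Lemma~\ref{lem:strips} for $\theta=10r/\ell_0$. Then
\begin{equation}\label{eq:param}
K\le B^{1/20},\qquad\ell_0\ge B^{50},\qquad\ell_k\ge B_k^{20},\qquad n(1-1/\ell_0)\le\ell_{k_*}\le n .
\end{equation}
Partition $Q_*=[0,\ell_{k_*})^2$ into nested squares. A square of level $k$ has side $\ell_k$, and a square of level $k+1$ has $B_k\times B_k$ children.

For each square $Q$, the algorithm computes four matrices $\hat a_Q$, which estimate the edge matrices of $F$. For each child $b$ of $Q$, it computes a matrix $U_b\in O(2)$ that aligns $b$ with its siblings. We describe the horizontal operations; the vertical ones are symmetric. By $\clip$ we mean radial projection onto the ball of radius $2$, in the norm $|\cdot|$ for edge matrices and in the norm $\|\cdot\|$ for $2\times2$ matrices.

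\paragraph{Step 1: local estimates.} Let $b$ be a square of level $0$. Its window consists of the grid points within $\ell_\infty$-distance $9r$ of its lower left corner. Record the integers $\lfloor\min\{|F(p)|,2r\}/\sigma\rfloor$ on the window. Draw independent copies of $F$ on the window until one of them gives the same integers, and call it $H_b$. Set $\hat a_b=\clip(\cE_bH_b)$.

\paragraph{Step 2: comparing two squares.} Let $b,b'$ be squares of level $i$ in the same row, with $b$ to the left of $b'$. Then $\ell_i^{-1}\E(\cE_b^0F)(\cE_{b'}^{1/3}F)^T=\mu(b,b')I$, where
$$
\mu(b,b')=\frac{\sqrt3}{4\ell_i}\sum_{t,t'}\frac1{n\sin(\pi(t'-t+\frac13)/n)}.
$$
Here $t$ and $t'$ range over the integer abscissae of $b$ and $b'$. All the terms are positive. If $\Delta$ is the distance modulo $n$ between the corners of $b$ and $b'$, it follows that
\begin{equation}\label{eq:signal}
\mu(b,b')\gtrsim\ell_i/\Delta .
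\end{equation}
This is the long-range signal. Define
$$
\hat Z(b,b')=\clip\Big(\frac{\hat a_b^0\,P_i\,(\hat a_{b'}^{1/3})^T}{\ell_i\,\mu(b,b')}\Big),
$$
where $P_i$ is the orthogonal projection on $\R^{\ell_i}$ chosen in Step 4.

Now let $Q,Q'$ be siblings of level $k$ in the same row, with $Q$ on the left, and put $i=\max\{k-2,0\}$. For a descendant $b$ of $Q$, let $U_b^Q$ be the product of the matrices $U$ along the path from $Q$ down to $b$, with $U_Q^Q=I$. Let $R(Q,Q')\in O(2)$ be a nearest orthogonal matrix to
$$
\hat T=\avg_{(b,b')}U_b^Q\,\hat Z(b,b')\,(U_{b'}^{Q'})^T.
$$
The average is over all pairs $b\subset Q$, $b'\subset Q'$ of level $i$ that lie in a common row. Put $R(Q',Q)=R(Q,Q')^T$ and $R(Q,Q)=I$.

\paragraph{Step 3: merging.} Let $Q$ have level $k+1$. Each child $o$ of $Q$ gives a candidate $U_b=R(o,b')R(b',b)$, where $b'$ is the child in the row of $o$ and the column of $b$. Keep the candidate that minimizes $\avg\|U_bR(b,b')-U_{b'}\|^2$, the average being over all pairs of children in a common row or column.

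Given matrices $a_b$ indexed by the children, form the sum $B_k^{-1/2}\sum_ba_b$ over each row of children, and concatenate these sums. Call the result $\Agg(a_b)$. Note that $\cE_Qg=\Agg(\cE_bg)$. Set $\hat a_Q=\clip(\Agg(U_b\hat a_b))$.

\paragraph{Step 4: the projections.} Once level $k$ is defined, draw $m$ uniformly from $\{0,\ldots,B_k^{10}-1\}$. Simulate $m$ independent data sets from the model. On each of them, compute the four matrices $\hat a_Q$ of a square of level $k$, using the projections already chosen. Let $P_k$ project onto the orthogonal complement of all their rows. These projections do not depend on the actual data.

\paragraph{Output.} Put $\hat f(p)=U_b^{Q_*}H_b(p)$ for $p\in b\cap\Z^2$, where $b$ has level $0$. Put $\hat f(p)=0$ at the remaining points of $\Z^2/n\Z^2$. Let $\hat x$ be the inverse discrete Fourier transform of $\hat f$.

\medskip
In Step 1, the expected number of trials is at most the number of possible records, which is bounded in terms of $\lambda$. For fixed $\lambda$ we have $k_*=O(\sqrt{\log n})$, so $B_k=n^{o(1)}$. Each level costs $n^2$ times a power of $B_k$, up to factors $n^{o(1)}$. The expected running time is therefore $n^{2+o(1)}$.

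\subsection{Proof of Theorem~\ref{thm:main} for $d=2$}

\paragraph{The projections.} Stack the four matrices $\hat a_Q$ of level $k$ into an $8\times\ell_k$ matrix $\hat a$, and let $\Sigma_k=\ell_k^{-1}\E\hat a^T\hat a$. This matrix is the same for all squares of level $k$. We claim that, given the earlier projections, with probability $1-O(1/B_k)$,
\begin{equation}\label{eq:P}
\|P_k\Sigma_kP_k\|^2\le B_k^{-9},\qquad{\rm rank}(I-P_k)\le8B_k^{10}.
\end{equation}
Let $\hat a_0,\hat a_1,\ldots$ be independent copies of $\hat a$, and let $P^{(m)}$ be the projection defined by $\hat a_1,\ldots,\hat a_m$. Then
$$
\E\|P^{(m)}\Sigma_kP^{(m)}\|^2=\ell_k^{-2}\E\|\hat a_0P^{(m)}\hat a_{m+1}^T\|^2\lesssim\ell_k^{-1}\E\|\hat a_0(P^{(m)}-P^{(m+1)})\|^2,
$$
because $P^{(m+1)}\hat a_{m+1}^T=0$ and $\|\hat a\|^2\le16\ell_k$. The right side sums over $m$ to $O(1)$. Markov's inequality proves the claim.

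So \eqref{eq:P} holds at all levels with probability $1-O(1/B)$. Whatever the projections are, $|\hat f|=|H_b|$ on $b$, so the conditional expected error is $O(1)$. From now on we fix projections that satisfy \eqref{eq:P}.

\paragraph{Reference frames.} For the analysis only, we attach a matrix $\gamma_Q\in O(2)$ to each square. At level $0$, $\gamma_b$ minimizes $\|\gamma H_b-F\|_b$. At higher levels, $\gamma_Q$ minimizes
$$
X_Q=\avg_b\|u_b-I\|^2,\qquad u_b=\gamma_QU_b\gamma_b^{-1},
$$
where $b$ runs over the children of $Q$. Ties are broken in the orthonormal frame obtained from two fixed values of $F$ in the square. Put $a_Q=\gamma_Q\hat a_Q$, so that $a_Q=\clip(\Agg(u_ba_b))$. We will use two properties repeatedly.

\emph{Symmetry.} Replacing $F$ by $\gamma F$ does not change the data, and it replaces every $\gamma_Q$ by $\gamma\gamma_Q$. In particular, $a_Q$ is an odd function of $F$.

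\emph{Locality.} The matrices $a_Q$ and $\gamma_Q$ depend only on the values of $F$ within distance $9r$ of $Q$, and on the random draws made in Step 1 for squares inside $Q$. Those draws can be represented by extra independent Gaussian coordinates. By Lemma~\ref{lem:strips}, Corollary~\ref{cor:BL} applies with constant $K$ to quantities attached to distinct rows, or to distinct columns, of squares of a common level.

\medskip
We follow three quantities, each maximized over the squares and directions that occur in the algorithm at level $k$:
\begin{align*}
e_k^2&=\E|a_Q-\cE_QF|^2,\\
\eps_k^2&=\E\|Z(b,b')-I\|^2,\qquad\text{where }Z(b,b')=\gamma_b\hat Z(b,b')\gamma_{b'}^{-1},\\
\delta_k^2&=\E\|\gamma_QR(Q,Q')\gamma_{Q'}^{-1}-I\|^2 .
\end{align*}
The first two will stay small, and the third will be summable.

\begin{Lemma}\label{lem:base}
At level $0$, $\E\|\gamma_bH_b-F\|_b^2\lesssim\ell_0^{-1/5}$ and $e_0\lesssim B^{-5}$.
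\end{Lemma}

\begin{proof}
The field $H_b$ is drawn from the conditional law of $F$ given the record, so it has the law of $F$. We may write $H_b=h+\sigma\xi'$, where $(h,\xi')$ has the law of $(f,\xi)$. With probability at least $1-1/r$, all of $|F|,|H_b|,|\xi|,|\xi'|$ are at most $r$ on the window. In that case $||h|^2-|f|^2|\lesssim\sigma r^2$ there, so Theorem~\ref{thm:local} applies. The terms $\sigma\xi$ and $\sigma\xi'$ add $O(\sigma^2)$ to its bound. Clipping adds at most $(|\cE_bF|-2)_+$ to the error of an edge matrix. This has an exponentially small second moment, because the columns of $\cE_bF$ are independent Gaussians with mean square $1+\sigma^2$.
\end{proof}

\begin{Lemma}\label{lem:merge}
If $Q$ has level $k+1$, then
$$
\E X_Q\lesssim\delta_k^2,\qquad\E X_Q^2\lesssim\delta_k^4+K\delta_k^2/B_k,\qquad\Big\|\avg_bu_b-I\Big\|\le X_Q .
$$
\end{Lemma}

\begin{proof}
Let $W$ be the average of $\|\gamma_bR(b,b')\gamma_{b'}^{-1}-I\|^2$ over pairs of children in a common row or column. For a candidate in Step 3, put $w_b=U_b\gamma_b^{-1}$. Then $\|U_bR(b,b')-U_{b'}\|$ and $\|w_b-w_{b'}\|$ differ by at most $\|\gamma_bR(b,b')\gamma_{b'}^{-1}-I\|$.

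For the candidate given by $o$, the triangle inequality shows that $\avg_o\avg_b\|\gamma_ow_b-I\|^2\lesssim W$. So some candidate has cost $O(W)$, and hence so does the chosen one. For the chosen one, $\|w_b-w_{b'}\|^2$ therefore has average $O(W)$ over pairs in a common row or column. Joining two children by a row step and a column step gives the same bound over all pairs. Thus $X_Q\lesssim W$.

Now $\E W\le\delta_k^2$. Group the horizontal pairs by rows and the vertical pairs by columns. The average over one group is bounded and has mean at most $\delta_k^2$. By \eqref{eq:var}, $\Var W\lesssim K\delta_k^2/B_k$.

Finally, $\gamma_Q$ is optimal against rotations, so $\avg u_b$ is symmetric. For orthogonal $u$, the symmetric part of $u-I$ is $-\frac12(u-I)^T(u-I)$. This gives the last claim.
\end{proof}

\begin{Lemma}\label{lem:edge}
If $\delta_j\le1/B_j$ for all $j<k$, then $e_k\lesssim K^2B^{-1/2}$.
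\end{Lemma}

\begin{proof}
Define the increment of a square to be $a_b-\cE_bF$ at level $0$, and $a_Q-\Agg(a_b)$ at higher levels. Let $d_j^2$ be the largest mean square of an increment at level $j$. For $Q$ of level $k$, the matrix $a_Q-\cE_QF$ is the sum, over $j\le k$, of the increments of level $j$, aggregated $k-j$ times. Increments are local. They are also odd in $F$, and hence centred. Apply \eqref{eq:var} within each row of squares of level $j$. The contribution of level $j$ then has mean square at most $Kd_j^2$, and so
\begin{equation}\label{eq:tele}
e_k\le\sqrt K\sum_{j\le k}d_j .
\end{equation}
Note that the factor $\sqrt K$ appears only once.

We have $d_0=e_0\lesssim B^{-5}$. We show by induction that $d_{j+1}\lesssim K^{3/2}B_j^{-1/2}$ for $j<k$, which proves the lemma. For $Q$ of level $j+1$,
$$
|a_Q-\Agg(a_b)|\le|\Agg((u_b-I)a_b)|+(|\Agg(a_b)|-2)_+ .
$$
Since $|a_b|\le2$, the first term is at most $2(B_jX_Q)^{1/2}$. By Lemma~\ref{lem:merge}, its $L_2$ norm is $O(B_j^{-1/2})$.

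For the second term, the proof of \eqref{eq:tele} and the induction hypothesis show that $\Agg(a_b)-\cE_QF$ has $L_2$ norm $O(K^2B^{-1/2})$. Hence $\E|\Agg(a_b)|^2\le2$. The quantity $|\Agg(a_b)|^2$ is the average, over the $B_j$ rows, of $|B_j^{-1/2}\sum a_b|^2$. By Corollary~\ref{cor:BL}, each of these has second moment $O(K^2)$, and their average has variance $O(K^3/B_j)$. This variance bounds the mean square of the second term.
\end{proof}

The next lemma shows that small errors in the edge matrices cause a small \emph{relative} error in the long-range signal, even though that signal is weak.

\begin{Lemma}\label{lem:far}
$\eps_k^2\lesssim K^2e_k+B_k^{-3}$.
\end{Lemma}

\begin{proof}
Write $\ell=\ell_k$, $P=P_k$, $\mu=\mu(b,b')$ and $S(v,v')=\ell^{-1}vPv'^T$. The squares $b,b'$ lie in a common square of level at most $k+3$, so $\mu\gtrsim B_k^{-3}$ by \eqref{eq:signal}. By \eqref{eq:signal} and Lemma~\ref{lem:strips}(b), the fields on which they depend have correlation $\rho\lesssim K\mu$.

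Put $a=a_b^0$, $a'=a_{b'}^{1/3}$, $g=\cE_b^0F$ and $g'=\cE_{b'}^{1/3}F$. Clipping does not increase the distance to $I$, so it suffices to bound $\mu^{-2}\E\|S(a,a')-\mu I\|^2$. We have
$$
S(a,a')=S(g,g')+S(a-g,a')+S(g,a'-g').
$$
The pairs of corresponding columns of $g,g'$ are independent and identically distributed Gaussians. Diagonalizing $P$ and using \eqref{eq:param} and \eqref{eq:P} gives
$$
\E\|S(g,g')-\mu I\|^2\lesssim\mu^2(B_k^{10}/\ell)^2+1/\ell\lesssim\mu^2B_k^{-3}.
$$

Let $(v,v')$ be one of the other two pairs. Then $\|S(v,v')\|^2=\inr{\Phi(v),\Phi(v')}$, where $\Phi(v)=\ell^{-1}Pv^TvP$. The matrix $\Phi(v)$ is even in $F$ and has norm at most $|v|^2$. After averaging over the independent draws of Step 1, Lemma~\ref{lem:even} gives
$$
\E\|S(v,v')\|^2\le\|\E\Phi(v)\|\,\|\E\Phi(v')\|+\rho^2(\E|v|^4\,\E|v'|^4)^{1/2}.
$$
We have $0\preceq\E\Phi(v)\preceq2P\Sigma_kP+4\ell^{-1}P$, and likewise for $v'$. So the first term is $O(B_k^{-9})=O(\mu^2B_k^{-3})$. Since $|a|\le2$ and $|g|>2$ has exponentially small probability, $\E|a-g|^4\lesssim e_k^2+1/\ell$, and likewise for $a'-g'$. So the second term is $O(K^2\mu^2(e_k+\ell^{-1/2}))$. The claim follows from \eqref{eq:param}.
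\end{proof}

In the last lemma, the alignment errors of the earlier levels cancel to first order. This is what stops them from accumulating.

\begin{Lemma}\label{lem:contract}
Let $i=\max\{k-2,0\}$ and $M=\ell_k/\ell_i$. If $\eps_i\le1/4$, then
$$
\delta_k^2\lesssim\frac{K\eps_i^2}M+\sum_{i\le j<k}\Big(\eps_i^2+\delta_j^2+\frac K{B_j}\Big)\delta_j^2 .
$$
\end{Lemma}

\begin{proof}
Fix $Q,Q'$ as in Step 2. For a pair $(b,b')$, put $u=\gamma_QU_b^Q\gamma_b^{-1}$, $u'=\gamma_{Q'}U_{b'}^{Q'}\gamma_{b'}^{-1}$ and $N=Z(b,b')-I$. Then
\begin{equation}\label{eq:T}
T:=\gamma_Q\hat T\gamma_{Q'}^{-1}=\avg uu'^T+\avg N+\avg(uNu'^T-N).
\end{equation}
For each level in $(i,k]$, average the quantities $X_{Q''}$ over the squares $Q''$ of that level contained in $Q\cup Q'$. Let $X$ be the sum of these averages. The matrices $u,u'$ are products of at most two of the matrices $u_b$. By Lemma~\ref{lem:merge}, all of
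$$
\avg\|u-I\|^2,\qquad\avg\|u'-I\|^2,\qquad\|\avg u-I\|,\qquad\|\avg u'-I\|
$$
are $O(X)$. Here we use that the average over pairs gives equal weight to all $b\subset Q$, and to all $b'\subset Q'$. Hence the first term in \eqref{eq:T} is $I+O(X)$.

By symmetry, $\E\avg N$ commutes with $O(2)$. So it equals $\kappa I$ for a real $\kappa$ with $|\kappa|\le\eps_i$. Grouping the pairs into the $M$ rows and using \eqref{eq:var}, we get $\Var(\avg N)\le K\eps_i^2/M$.

The third term in \eqref{eq:T} is $O(\sqrt{XY})$, where $Y=\avg\|N\|^2$. Since $N$ is bounded, the same grouping gives $\E Y\le\eps_i^2$ and $\Var Y\lesssim K\eps_i^2/M$. Therefore $\E XY\le\eps_i^2\E X+\E X^2+\Var Y$. Altogether,
$$
\E\|T-(1+\kappa)I\|^2\lesssim\E X^2+\eps_i^2\E X+K\eps_i^2/M .
$$
The matrix $\gamma_QR(Q,Q')\gamma_{Q'}^{-1}$ is a nearest orthogonal matrix to $T/(1+\kappa)$. Its distance from $I$ is thus at most $2\|T/(1+\kappa)-I\|$. Now apply Lemma~\ref{lem:merge} to bound $\E X$ and $\E X^2$.
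\end{proof}

\paragraph{The induction.} We claim that $\delta_k\le1/B_k$ for all $k<k_*$, if $B$ is large. Assume this for all $j<k$. By Lemmas~\ref{lem:edge} and~\ref{lem:far} and by \eqref{eq:param},
$$
\eps_i^2\lesssim K^4B^{-1/2}\le B^{-3/10}.
$$
So the sum in Lemma~\ref{lem:contract} is $O(B^{-3/10}B_k^{-2})$. If $k\ge2$, then $M\gtrsim B_k^2$, and the remaining term is $O(B^{-1/4}B_k^{-2})$. If $k\le1$, then $i=0$ and Lemmas~\ref{lem:base} and~\ref{lem:far} give $\eps_0^2\lesssim B^{-3}$, so that term is again $O(B^{-1/4}B_k^{-2})$. Thus $\delta_k^2\lesssim B^{-1/4}B_k^{-2}$, which proves the claim.

\paragraph{The error of the output.} Let $p$ be uniform in $Q_*\cap\Z^2$, and let $b_k$ be the square of level $k$ that contains it. Then $\gamma_{Q_*}\hat f(p)=u_{b_{k_*-1}}\cdots u_{b_0}\gamma_{b_0}H_{b_0}(p)$. Hence
$$
|\gamma_{Q_*}\hat f(p)-f(p)|\le|\gamma_{b_0}H_{b_0}(p)-f(p)|+|H_{b_0}(p)|\sum_k\|u_{b_k}-I\| .
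$$
By Lemma~\ref{lem:base}, the first term has $L_2$ norm $O(\ell_0^{-1/10})$. The variable $H_{b_0}(p)$ is Gaussian, and $\E\|u_{b_k}-I\|^4\lesssim\delta_k^2$ by Lemma~\ref{lem:merge}. So the second term has $L_2$ norm at most $C\sum_k\delta_k^{1/2}\lesssim B^{-1/2}$. The points outside $Q_*$ form a fraction $O(1/\ell_0)$ of all points. We conclude that $\E\,\err(\hat x,x)\lesssim1/B$, and $B$ is a fixed positive power of $\min\{\lambda,n\}$, up to rounding. \qed

\subsection{Higher Dimensions}\label{sec:high}

Let $d\ge3$ and argue by induction; constants may now depend on $d$. On a coordinate hyperplane at integer height, $f$ and the counts follow the model in dimension $d-1$, with $\lambda/3$ photons per pixel. Let $\delta$ be the error bound in that model.

Compute an estimate $g_i$ of $f$ on each hyperplane $\{p_d=i\}$. Compute also an estimate $g$ on $\{p_1=j\}$, for a uniformly random integer $j$ modulo $n$. Let $\gamma_i$ and $\gamma$ be the elements of $O(2)$ that best align these estimates with $f$. Let $\Lambda_i$ be the set of $n^{d-2}$ integer points with $p_d=i$ and $p_1=j$. Choose $U_i\in O(2)$ to minimize $\|U_ig_i-g\|_{\ell_2(\Lambda_i)}$, and output $U_ig_i$ on the $i$-th hyperplane.

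Put $u_i=\gamma U_i\gamma_i^{-1}$. By the choice of $U_i$,
$$
\|(u_i-I)f\|_{\ell_2(\Lambda_i)}\le2\|\gamma_ig_i-f\|_{\ell_2(\Lambda_i)}+2\|\gamma g-f\|_{\ell_2(\Lambda_i)}.
$$
Averaged over $i$ and $j$, the right side has mean square $O(\delta n^{d-2})$. With probability $1-O(1/n)$, the $2\times2$ Gram matrix of the values of $f$ on $\Lambda_i$ is at least $n^{d-2}I/4$. So $\E\avg_i\|u_i-I\|^2\lesssim\delta+1/n$. By the Cauchy--Schwarz inequality, the output has expected error $O(\delta+(\delta+1/n)^{1/2})$. The cost is $n+1$ runs in dimension $d-1$, together with $O(n^d\log n)$ further operations. This completes the proof of Theorem~\ref{thm:main}.

\section{Connection with Results on Linear Estimation}\label{sec:linear}

We first prove the lower bound, using mutual information in the spirit of \cite{EE}.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
The counts are independent given $x$, so $I(x;y)\le\sum_pI(x;y_p)$. The conditional mean of $y_p$ is $3^{-d}\lambda W$, where $W$ is a standard exponential variable. Compare with the Poisson law of mean $3^{-d}\lambda$. This gives $I(x;y_p)\le3^{-d}\lambda\,\E W\log W$. Since $\E W\log W=0.42\ldots$, we obtain $I(x;y)\le\lambda n^d/2$.

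Let $\eps=\E\,\err(\hat x,x)$. Apply the optimal element of $O(2)$ to $\hat x$, with its angle rounded to a multiple of $2\pi/n$. The resulting vector $\tilde x$ has mean squared error at most $(\sqrt\eps+2\pi/n)^2$ per pixel, and $I(x;\tilde x)\le I(x;y)+\log(2n)$. The rate--distortion bound for a complex Gaussian source now gives
$$
(\sqrt\eps+2\pi/n)^2\ge\exp\big(-\lambda/2-n^{-d}\log(2n)\big).\qedhere
$$
\end{proof}

The linear analogue of \eqref{eq:model} is to observe the complex values $f(p)+\sigma\xi_p$, with $\sigma^2=3^d/\lambda$. The optimal error is then $1/(1+\lambda)$. So in both problems, error $\eps$ is reached with a number of photons per pixel that is polynomial in $1/\eps$ and does not depend on $n$, once $n$ is large. In this sense the conclusion of \cite{EM}, that the missing phase does not change the order of the cost, holds for a single unmasked diffraction pattern.

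The comparison is not sharp in $\lambda$. The exponent $c_d$ given by our proof is very small, and we do not know whether the rate $1/\lambda$ can be attained. We have also not located a critical value of $\lambda$. Step 1 of the algorithm has a very large cost as a function of $\lambda$, so the algorithm is not meant for practical use. Finally, the proof relies on Gaussian pixels and on an exactly known cubical support. Other pixel distributions and other supports remain to be treated.

\begin{thebibliography}{99}
\bibitem{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly and N. Srivastava. Group synchronization on grids. \emph{Math. Stat. Learn.} 1, 2018. arXiv:1706.08561.
\bibitem{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem{BEGM} A. Barnett, C. L. Epstein, L. Greengard and J. Magland. Geometry of the phase retrieval problem. \emph{Inverse Problems} 36, 2020. arXiv:1808.10747.
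\bibitem{BS} Yu. M. Bruck and L. G. Sodin. On the ambiguity of the image reconstruction problem. \emph{Opt. Commun.} 30, 1979.
\bibitem{CLS} E. J. Cand\`es, X. Li and M. Soltanolkotabi. Phase retrieval from coded diffraction patterns. \emph{Appl. Comput. Harmon. Anal.} 39, 2015.
\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280, 2015.
\bibitem{EM} Y. C. Eldar and S. Mendelson. Phase retrieval: stability and recovery guarantees. \emph{Appl. Comput. Harmon. Anal.} 36, 2014. arXiv:1211.0872.
\bibitem{EE} V. Elser and S. Eisebitt. Uniqueness transition in noisy phase retrieval. \emph{New J. Phys.} 13, 2011. arXiv:1009.4693.
\bibitem{Fan} A. Fannjiang. Absolute uniqueness of phase retrieval with random illumination. \emph{Inverse Problems} 28, 2012.
\bibitem{Fienup} J. R. Fienup. Phase retrieval algorithms: a comparison. \emph{Appl. Opt.} 21, 1982.
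\bibitem{Hayes} M. H. Hayes. The reconstruction of a multidimensional sequence from the phase or magnitude of its Fourier transform. \emph{IEEE Trans. Acoust. Speech Signal Process.} 30, 1982.
\bibitem{HL} G. Huang and S. Li. PhaseLift for coded diffraction patterns: optimal sampling rate. arXiv:2608.02450, 2026.
\bibitem{IL} D. Izraelevitz and J. S. Lim. A new direct algorithm for image reconstruction from Fourier transform magnitude. \emph{IEEE Trans. Acoust. Speech Signal Process.} 35, 1987.
\bibitem{KP} H. Kunz and C.-E. Pfister. First order phase transition in the plane rotator ferromagnetic model in two dimensions. \emph{Comm. Math. Phys.} 46, 1976.
\bibitem{LFB} R. G. Lane, W. R. Fright and R. H. T. Bates. Direct phase retrieval. \emph{IEEE Trans. Acoust. Speech Signal Process.} 35, 1987.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan. The large sieve. \emph{Mathematika} 20, 1973.
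\bibitem{SVW} A. J. Sommese, J. Verschelde and C. W. Wampler. Symmetric functions applied to decomposing solution sets of polynomial systems. \emph{SIAM J. Numer. Anal.} 40, 2002.
\end{thebibliography}

\end{document}
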